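# Supersingular curves of genus five and six exist in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every prime $p$ there are smooth supersingular curves of genus $5$ and of genus $6$ over $\overline{\mathbb F}_p$. Existence in every characteristic was previously known for genus at most $4$. For $p\ge 23$ our curves are normalized fibres of the addition map $\Theta\times\Theta\times\Theta\to A$ on a supersingular abelian surface. This resembles the construction of Recillas that Beauville and Ritzenthaler used for abelian threefolds.

## 1. Introduction

A smooth projective curve over $k=\overline{\mathbb F}_p$ is *supersingular* if its Jacobian is isogenous to a product of supersingular elliptic curves. It is a long-standing problem to decide for which $g$ such a curve of genus $g$ exists in every characteristic.

**Previous results.** Existence for all $p$ is due to Deuring for $g=1$, to Serre for $g=2$, and to Oort for $g=3$; see [BP, §1] for references. Kudo, Harashita and Senda [KHS] proved it for $g=4$. For $g=5,6$ the best results known to me are the following.

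- Every genus occurs for $p=2$ (van der Geer and van der Vlugt [GV]).
- Quotients of Fermat curves give examples under congruence conditions on $p$; see [Ek] and [BP, §1.4].
- Genus $5$ occurs for $p\equiv3\pmod 4$ and for odd $p<100$ (Booher and Pries [BP, Theorems 1.2 and 1.3]).
- A computer search by Ohashi [Oh] gives genus $5$ for $13<p<10^5$ and genus $6$ for $7<p<10^5$.

Each of these covers finitely many primes or imposes a congruence condition. We settle both genera.

**Theorem A.** *For every prime $p$ there exist smooth supersingular curves of genus $5$ and of genus $6$ over $\overline{\mathbb F}_p$.*

The primes $p<23$ are covered by known examples (§7). The new result is the following, and its proof uses no computer calculation.

**Theorem B.** *Let $p\ge23$ and $g\in\{5,6\}$. There are a smooth curve $X$ of genus $2$ over $k$ and a point $P\in X$ such that the normalization of*
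$$\{(x_1,x_2,x_3)\in X^3 : x_1+x_2+x_3\sim 3P\}\tag{1}$$
*is an irreducible supersingular curve of genus $g$.*

**The method.** Following Recillas [Re], Beauville and Ritzenthaler [BR] view the curve $\Theta\cap(\Theta+a)$ on an abelian threefold $A$ as the curve of decompositions of the divisors in a pencil. It is thus a fibre of the addition map $\Theta\times\Theta\to A$, and has genus $7$. Up to isogeny, its Jacobian is the product of $A$ and the Jacobian of a resolvent curve that moves with $a$. The fibre becomes singular when $a\in\mathbf 2_*\Theta$.

Our construction is a similar one on an abelian surface, with three summands. The general fibre again has genus $7$. We place $a$ on the degeneracy divisor $\mathbf 3_*\Theta$, where the genus drops to $6$, and to $5$ at the double points. Then $A$ moves in a complete supersingular family, and only a resolvent of genus $2$ or $1$ must be made supersingular. Reduction to factors of dimension at most two also underlies [KHS].

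The difficulty is to show that the solutions are not all degenerate. In genus $6$ we do this with an inequality for families of $p$-rank one (§5). It is modelled on Igusa's proof, by a differential equation, that the Hasse polynomial has simple roots [Ig].

In §§2–6 we assume $p\ge23$.

## 2. Preliminaries

### 2.1. The construction

Let $X$ be smooth of genus $2$, and let $P\in X$ be a non-Weierstrass point. The pencil $|3P|$ defines a triple cover $t:X\to\mathbb P^1$ with $t^*\infty=3P$. Its branch divisor $\mathrm{Br}$ has degree $8$ and multiplicities at most $2$. Let $e\ge1$ be the number of totally ramified points.

The *resolvent* $H=H(X,P)$ is the double cover of $\mathbb P^1$ defined by the discriminant of $t$, with the square factor at $\infty$ removed. It is branched along $\mathrm{Br}-2\infty$, so it is a stable curve of genus $2$ with $e-1$ nodes. The construction works in families.

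**Lemma 2.1.** *Suppose $e\le2$. The normalization $Y$ of (1) is irreducible of genus $7-e$. If $X$ and the normalization of $H$ are supersingular, then so is $Y$.*

*Proof.* The curve (1) parametrizes orderings of the fibres of $t$. Since $t$ has a simple branch point, its monodromy group is $S_3$, and $Y$ is its Galois closure. Riemann–Hurwitz gives $2g(Y)-2=-12+4e+3(8-2e)$.

The quotient of $Y$ by a transposition is $X$, and $Y/A_3$ is the normalization of $H$. Each irreducible representation of $S_3$ is spanned by vectors fixed by $A_3$ or by a transposition. So the Jacobians of these quotients generate that of $Y$. ∎

### 2.2. Standard facts in genus two

For a family of stable curves of genus $2$, let $\mathbb E$ be the Hodge bundle and $\Phi$ the absolute Frobenius of the base.

**(F1)** We have $10\,c_1(\mathbb E)=\delta_0+2\delta_1$, where $\delta_0,\delta_1$ are the boundary classes [Mu]. A curve of compact type has the same deformation space as its polarized Jacobian. The Kodaira–Spencer map identifies the cotangent bundle of this space with $\mathrm{Sym}^2\mathbb E$. An abelian surface of $p$-rank $0$ is supersingular.

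**(F2)** The logarithmic de Rham bundle $\mathbb H$ has rank $4$ and a perfect alternating pairing. It has two Lagrangian subbundles, $\mathbb E$ and the conjugate subbundle $\mathbb H^c$, and $\mathbb H/\mathbb H^c\cong\Phi^*\mathbb E$. Over the locus of compact type, the pairing and the map $\mathbb H\to\Phi^*\mathbb E$ are horizontal. Here $\mathbb H$ carries the Gauss–Manin connection and $\Phi^*\mathbb E$ its canonical connection. The composite
$$V:\mathbb E\to\Phi^*\mathbb E$$
is the Cartier operator. Its stable rank at a point is the $p$-rank of the fibre, toric rank included. See [Ka] for smooth families, and [FC], [Il], [EG] for the extension to the boundary.

**(F3)** If $V=0$ at a point, the fibre is of compact type, and the entries of $V$ generate the maximal ideal of its universal deformation ring. Indeed, $\mathbb E=\mathbb H^c$ at that point and $\mathbb H^c$ is horizontal. So the derivative of $V$ there is the Kodaira–Spencer map.

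### 2.3. The Moret-Bailly pencil

Moret-Bailly [MB] (see also [KO]) constructed a stable curve $\mathcal X\to\Gamma=\mathbb P^1$ of genus $2$ with the following properties.

- Its Jacobian $\mathcal A$ is an abelian scheme with supersingular fibres.
- Its Hodge bundle is $\mathbb E_X=\mathcal O(p)\oplus\mathcal O(-1)$.
- It has exactly $5(p-1)$ singular fibres, each consisting of two elliptic curves joined at a point.

Fix such a family. Let $F$ be the class of a fibre, $\omega$ the relative dualizing class, and $W$ the closure of the Weierstrass points. Put
$$\mathcal G=\mathcal O(p)\cdot\mathbb E_X=\mathcal O(2p)\oplus\mathcal O(p-1)\subset\mathrm{Sym}^2\mathbb E_X .$$

**Lemma 2.2.** *The surface $\mathcal X$ is smooth, and $\Gamma\to\overline{\mathcal M}_2$ is unramified. The Kodaira–Spencer map of the family vanishes on $\mathcal G$. Numerically, $W\equiv3\omega-6(p-1)F$.*

*Proof.* By (F1), $\deg\delta_1=5(p-1)$. So $\Gamma$ meets the boundary transversally, $\mathcal X$ is smooth, and the Kodaira–Spencer map $\mathrm{Sym}^2\mathbb E_X\to\Omega_\Gamma=\mathcal O(-2)$ is nonzero. For degree reasons it kills $\mathcal G$, and it is an isomorphism on the quotient $\mathcal O(-2)$.

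The class $W-3\omega$ is trivial on the generic fibre and has degree $0$ on every component of every fibre. Thus $W\equiv3\omega+cF$ for some $c$. Since $W$ is étale over $\Gamma$, we have $W\cdot(W+\omega)=0$. Noether's formula gives $\omega^2=7(p-1)$. Hence $84(p-1)+14c=0$. ∎

Let $U\subset\mathcal X$ be the complement of $W$ and of the singular fibres. The resolvents form a stable curve over $U$. For each nonzero section $\eta$ of $\mathcal A[3]$, let $R_\eta\subset U$ be the curve swept out by the effective divisors of class $K_X+\eta$. The group $\mathcal A[3]$ is étale over $\mathbb P^1$, hence constant.

A second totally ramified point $Q$ is the same as a nonzero $3$-torsion class $P-Q$. So the resolvent is smooth exactly on
$$U^\circ=U\smallsetminus\bigcup_\eta R_\eta .$$

### 2.4. Admissible covers

We use admissible covers [HM] of degree at most $3$. The theory is valid for $p>3$ by [Mo, §3].

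Their moduli stacks are proper. Near a given cover, the stack is obtained from $\overline M_{0,n}$ by adjoining a smoothing parameter $u_x$ for each node $x$ of the source, subject to $u_x^{e_x}=\epsilon_y$. Here $\epsilon_y$ is the smoothing parameter of the image node $y$, and $e_x$ is the ramification index. In degree at most $3$, at most one node above $y$ is ramified. So these stacks are smooth, and log étale over $\overline M_{0,n}$.

If a connected subcurve of the target contains a point of total ramification, its preimage is connected. We use this repeatedly.

## 3. Genus five

Let $\eta\ne0$ be a section of $\mathcal A[3]$. On a smooth fibre $X_s$, write the unique effective divisor of class $K+\eta$ as $P+\iota Q$, where $\iota$ is the hyperelliptic involution. Then $\eta=P-Q$, so $3P\sim3Q$ and $P\ne Q$. Thus $|3P|$ has no base point, and $P$ is not a Weierstrass point. We have
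$$\mathrm{Br}=2\infty+2t(Q)+\mathfrak d,$$
where $\mathfrak d$ has degree $4$ and multiplicities at most $2$.

Let $j_\eta(s)$ be the $j$-invariant of $\mathfrak d$. It is finite exactly when $e=2$, and it is then the $j$-invariant of the normalized resolvent. The other possible choice $(\iota Q,\iota P)$ for $(P,Q)$ gives an isomorphic cover. So we obtain a morphism $j_\eta:\Gamma\to\mathbb P^1$.

**Proposition 3.1.** *For some $\eta$, the map $j_\eta$ is nonconstant and takes a supersingular value at a point $s$ with $X_s$ smooth.*

By Lemma 2.1, this proves Theorem B for $g=5$.

*Proof.* Call $\eta$ *mixed* at a singular fibre $E_1\cup E_2$ if both of its components in $E_1[3]\times E_2[3]$ are nonzero. At each singular fibre, exactly $16$ nonzero sections are not mixed.

Fix a singular fibre $X_{s_0}$. Consider the sections that are mixed at $s_0$ and have neither component there fixed by an automorphism of order $3$ of $(E_i,0)$. There are at least $6\cdot6=36$ of them. Since $16/36<1/2$, one of them is mixed at more than half of the singular fibres. Fix such an $\eta$. Suppose it is mixed at $b$ singular fibres and not mixed at $a$ of them, so that $b>a$.

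*Step 1: $j_\eta(s)=\infty$ wherever $\eta$ is mixed.* Let $X'\to T$ be the admissible limit at $s$ of the generic triple cover. The dual graph of $X'$ is a tree. Choose a node $x$ separating its two elliptic components. The image of $x$ divides $T$ into two parts $T_1,T_2$, with preimages $X_1,X_2$. Say $P\in X_1$. Then $X_1$ is connected, so it lies on one side of $x$.

If also $Q\in X_1$, then the limit of $P-Q$ is trivial on the elliptic curve on the other side of $x$. Since $\eta$ is mixed, we conclude that $Q\in X_2$. So $X_2$ is connected too, and $X_1\cap X_2=\{x\}$. Hence $x$ is totally ramified and each $X_i$ has arithmetic genus $1$.

The ramification divisor of $X_i\to T_i$ has degree $6$. The point $x$ contributes $2$, and $P$ or $Q$ contributes $2$. Thus $\mathfrak d$ specializes with degree $2$ on each $T_i$, which gives $j_\eta(s)=\infty$.

*Step 2: $j_\eta$ is nonconstant.* Otherwise $j_\eta\equiv\infty$ by Step 1, and the generic cover has a third totally ramified point. Apply Step 1 at $s_0$. One of the $T_i$ then carries just two branch points, both of total ramification.

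This $T_i$ is irreducible, and $X_i\to T_i$ is branched over three points, all totally ramified. It is therefore a cyclic cover. Its deck group fixes $x$ and whichever of $P,Q$ lies on $X_i$. So it fixes the corresponding component of $\eta$, contrary to our choice.

*Step 3: counting.* The separable degree $d$ of $j_\eta$ is at least the number of its poles, so $d\ge b$. For $p\ge23$ there are at least three supersingular $j$-invariants. Apply Riemann–Hurwitz to the separable part of $j_\eta$: three values have at least
$$3d-(2d-2)=d+2>a$$
distinct preimages. By Step 1, no preimage of a supersingular value is a mixed singular fibre. So at least one is a smooth fibre. ∎

## 4. Degenerations of the resolvent

### 4.1. The Hurwitz space

Let $\mathcal M$ be the stack of admissible triple covers $X'\to T$ such that:

- $T$ is a stable $7$-pointed curve of genus $0$;
- the cover is simply branched over the first six points;
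- it is totally ramified, at a point $P$, over the seventh point $\infty$;
- $X'$ is of compact type.

Write $X$ for the stable model of $X'$. The interior of $\mathcal M$ is étale over $M_{0,7}$. By §2.1 it is also étale over $\mathcal M_{2,1}$.

A node of $T$ divides it into $T_1\ni\infty$ and $T_2$. Say the node has *type $i$* if $T_2$ contains $i$ marked points, so that $2\le i\le5$. The preimage of $T_1$ is connected and $X'$ is of compact type. So each connected component above $T_2$ has just one point above the node. Exactly one of these components has degree greater than $1$. Riemann–Hurwitz leaves the following possibilities for it.

| type $i$ | 2 | 3 | 4 | 5 |
|---|---|---|---|---|
| degree (= ramification index at the node) | 3 | 2 | 3 | 2 |
| genus | 0 | 1 | 1 | 2 |

Let $D_i\subset\mathcal M$ be the reduced boundary divisor of type $i$. The boundary divisors of $\overline M_{0,7}$ of types $2,3,4,5$ pull back to $3D_2$, $2D_3$, $3D_4$, $2D_5$.

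Let $\Omega_7$ and $\Omega_6$ be the pullbacks to $\mathcal M$ of the logarithmic cotangent bundles of $\overline M_{0,7}$ and of $\overline M_{0,6}$ (forget $\infty$). Let $\Psi$ be the cotangent line of $T$ at $\infty$. Then $\Omega_7$ is the logarithmic cotangent bundle of $\mathcal M$. There are an exact sequence and an isomorphism
$$0\to\Omega_6\to\Omega_7\to\Psi\to0,\qquad \Psi\cong(\omega_{X'}|_P)^{\otimes3}.$$

**Lemma 4.1.** *The Weierstrass divisor of $\overline{\mathcal M}_{2,1}$ pulls back to $D_5$. Moreover $\omega_{X'}|_P\cong\omega_X|_P\otimes\mathcal O(D_5)$.*

*Proof.* Since $\mathcal M$ is smooth, it suffices to check both claims at the generic points of the boundary.

Along $D_2,D_3,D_4$ the point $P$ lies on a component of positive genus, so $X'\to X$ is an isomorphism near $P$. Along $D_2$ this component has genus $2$ and $|3P|$ has no base point. Along $D_3$ and $D_4$ it is elliptic, with a point $O$ mapping to the node of $X$. There $3P\sim2O+O'$ for some $O'\ne P$, so $2P\not\sim2O$. In each case $(X,P)$ is off the Weierstrass divisor.

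Each component of $D_5$ dominates the Weierstrass divisor. Near the generic point of the latter, write $X$ as $y^2=f(x)=x+O(x^2)$. Use the formal coordinate $v$ with $v^2=x$ and $y=v+O(v^3)$. Then $u=v(P)$ is an equation for the Weierstrass divisor.

Let $G(x)$ be the Taylor polynomial of degree $2$ of $y$ at $P$. We may take $t=(y+G)/(x-u^2)^3$. Substitute $v=u\zeta$. Modulo $u$,
$$\frac{y+G}{u}\equiv\zeta+1+\frac{\zeta^2-1}{2}-\frac{(\zeta^2-1)^2}{8}=-\frac{(\zeta+1)^3(\zeta-3)}8,$$
and therefore
$$u^5t\equiv-\frac{\zeta-3}{8(\zeta-1)^3}.$$
This function has degree $3$ and three distinct critical values, attained at $\zeta=1,4,\infty$. So the $\zeta$-line is the component of $X'$ containing $P$. Its node with the genus $2$ component is $v\cdot\zeta^{-1}=u$, so $u$ is also an equation for $D_5$. The second claim follows from $dv=u\,d\zeta$. ∎

Let $\beta:\mathrm{Sym}^2\mathbb E_X\to\Omega_7\to\Psi$ be the Kodaira–Spencer form of $X$ in the direction that moves only the seventh branch point.

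**Lemma 4.2.** *On the open part of $\mathcal M$ where $X$ is smooth, the divisor of $\det\beta$ is $8D_5$. In particular, $\beta$ is nondegenerate on the interior.*

*Proof.* On the interior, choose local coordinates in which the cover is $\tau=z^3$ at $P$. Moving the branch point has Kodaira–Spencer cocycle $\partial/\partial\tau$ on a punctured neighbourhood of $P$. Take $\alpha=(a_0+a_1z+\cdots)dz$ and $\alpha'=(a_0'+a_1'z+\cdots)dz$. Up to an overall sign,
$$\beta(\alpha,\alpha')=\operatorname{Res}_P\frac{\alpha\alpha'}{d\tau}=\frac{a_0a_1'+a_1a_0'}3 .$$
In a basis $\alpha,\alpha'$ this gives $\det\beta=-(a_0a_1'-a_1a_0')^2/9$. So $\det\beta$ is a nonzero constant times the square of the Wronskian $\det\mathbb E_X\to(\omega_{X'}|_P)^{\otimes3}$.

On a smooth curve of genus $2$, the Wronskian has simple zeros at the Weierstrass points and no other zeros. By Lemma 4.1, its divisor on our open set is $D_5+3D_5$. ∎

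### 4.2. Degrees on curves in $\mathcal X$

Let $B\subset\mathcal X$ be an irreducible complete curve meeting $U^\circ$. Choose a smooth projective curve $C$ and a finite separable map $C\to B$ with two properties: the triple covers extend to a morphism $C\to\mathcal M$, and the resolvents extend to a family of admissible double covers. Let $H\to C$ be the stable model of the latter.

**Convention.** Degrees are computed on $C$ and divided by $\deg(C/B)$. They do not depend on the choice of $C$.

Put
$$\lambda=\deg\mathbb E_H,\qquad \mu=\deg\mathbb E_X=(p-1)\,B\cdot F,\qquad w=B\cdot W,\qquad n_i=\deg D_i\ge0 .$$
For $c\in C$, let $\operatorname{ord}_cV$ be the least order of vanishing at $c$ of an entry of the Cartier operator of $H$.

**Proposition 4.3.**

(a) *We have $\deg\Psi=4w+6\mu$, $\;n_3\le5\mu$, $\;n_5=w$, and*
$$\lambda=8w+3\mu+2n_3>0 .$$

(b) *The logarithmic Kodaira–Spencer map $\mathrm{Sym}^2\mathbb E_H\to\Omega_6$ is injective, with cokernel of degree $n_3$.*

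(c) *Every invertible subsheaf of $\mathbb E_H$ has degree at most $2\lambda$.*

(d) *If $c\in C$ does not lie over $U^\circ$, then $\operatorname{ord}_cV\le\operatorname{ord}_cD_3+7\operatorname{ord}_cD_5$.*

*Proof.* We use two standard formulas on $\overline M_{0,n}$. First, the cotangent class $\psi_r$ at the $r$-th point is the sum of the boundary divisors with coefficients $\frac{i(i-1)}{(n-1)(n-2)}$, where $i$ counts the marked points on the side not containing $r$. Second, the logarithmic canonical class is $\sum_r\psi_r$ minus the total boundary.

(a) Lemma 4.1 gives $n_5=w$. Together with Lemma 2.2 it gives
$$\deg\Psi=3\,\omega\cdot B+3w=4w+6\mu .$$
The table and (F1), applied to $X$, give $5\mu=n_3+n_4$. The formula for $\psi_7$ gives
$$30\deg\Psi=6n_2+12n_3+36n_4+40n_5 .$$
Combining these, $6n_2=80w+24n_3$.

Let $\Delta_2,\Delta_3$ be the degrees of the boundary divisors of $\overline M_{0,6}$ of types $2|4$ and $3|3$. Then $\Delta_2=3(n_2+n_4)$ and $\Delta_3=2n_3$. For the double cover $H$ we have $\deg\delta_0=2\Delta_2$ and $\deg\delta_1=\Delta_3/2$. So
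$$10\lambda=2\Delta_2+\Delta_3=80w+26n_3+6n_4=80w+30\mu+20n_3 .$$
Either $B$ dominates $\Gamma$ and $\mu>0$, or $B$ is a smooth fibre and $w=6$. Hence $\lambda>0$.

(b) The map is an isomorphism wherever $H$ is smooth. On $\overline M_{0,6}$ we have $\deg\sum\psi_r=\frac85\Delta_2+\frac95\Delta_3$. Hence
$$\deg\Omega_6=\tfrac35\Delta_2+\tfrac45\Delta_3=3\lambda+n_3,$$
while $\deg\mathrm{Sym}^2\mathbb E_H=3\lambda$.

(c) On the admissible double cover, the cotangent line at the $r$-th Weierstrass section has degree $\frac12\deg\psi_r\ge0$. These six degrees sum to $\frac45\Delta_2+\frac9{10}\Delta_3\le9\lambda$.

A nonzero regular differential on a smooth curve of genus $2$ vanishes at no more than one Weierstrass point. So an invertible subsheaf of $\mathbb E_H$ maps nontrivially to at least five of these lines. Its degree is therefore at most $9\lambda/5$.

(d) We may assume $V(c)=0$. By (F3), $H_c$ is of compact type. Also by (F3), $\nu=\operatorname{ord}_cV$ is the least order at $c$ of an element of the maximal ideal of its deformation ring. If $H_c$ is singular, the smoothing parameter of its node is such an element, and it has order $\operatorname{ord}_cD_3$.

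Suppose $H_c$ is smooth. Then $T_c$ has a single node, of type $5$, and $X_c$ is smooth. The completed local ring of $\mathcal M$ is $k[[h_1,h_2,h_3,u]]$, where the $h_i$ are coordinates on the deformation space of $H_c$ and $u$ defines $D_5$. Thus $\nu=\min_i\operatorname{ord}_ch_i$.

By Lemma 2.2 there are coordinates $x_1,x_2,x_3$ on the deformation space of $X_c$ in which the germ of $\Gamma$ below $c$ is $x_2=x_3=0$. The power series $x_2(h,u)$ and $x_3(h,u)$ vanish identically on the germ of $C$.

Suppose $\nu>7\operatorname{ord}_cu$. Then $x_2(0,u)$ and $x_3(0,u)$ are divisible by $u^8$. So along the arc $h=0$, the family $X$ agrees modulo $u^8$ with a family pulled back from $\Gamma$. The Kodaira–Spencer form of $\Gamma$ is degenerate, because it kills $\mathcal G$. Hence the form attached to $\partial/\partial u$ on this arc has determinant divisible by $u^7$.

But up to a unit, $\beta$ is the form attached to $u\,\partial/\partial u$. So $\det\beta$ is divisible by $u^9$ on the arc, contradicting Lemma 4.2. ∎

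## 5. Families of $p$-rank one

In this section degrees are not normalized.

**Lemma 5.1.** *Let $C$ be a smooth projective curve. Let $H\to C$ be a stable curve of genus $2$ whose generic fibre is smooth of $p$-rank $1$. Put*
$$\mathcal L=\ker V\subset\mathbb E,\qquad m=-\deg\mathcal L,\qquad\lambda=\deg\mathbb E,\qquad\sigma=\sum_c\operatorname{ord}_cV .$$

(a) *We have $2m=(p-1)\lambda-\sigma$.*

(b) *Suppose the Kodaira–Spencer map is not identically zero on $\mathcal L\cdot\mathbb E\subset\mathrm{Sym}^2\mathbb E$. Then the number $N$ of fibres of $p$-rank $0$ satisfies*
$$N+2g(C)-2\ \ge\ p\lambda+(p-1)m .$$

*Proof.* (a) The sheaf $\mathcal L$ is a line subbundle of both $\mathbb E$ and $\mathbb H^c$. These are Lagrangian, so both lie in $\mathcal L^\perp$. Put
$$\mathcal I=\mathcal L^\perp/\mathbb H^c\subset\Phi^*\mathbb E .$$
This is a line subbundle with quotient $\mathcal L^{-1}$, so $\deg\mathcal I=p\lambda-m$. The operator $V$ induces a nonzero map $\mathbb E/\mathcal L\to\mathcal I$ with $\sigma$ zeros. Hence $\sigma=(p\lambda-m)-(\lambda+m)$.

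(b) Consider the projection
$$\xi:\mathcal I\to\Phi^*\mathbb E/\Phi^*\mathcal L .$$
It is nonzero, because $V$ is not nilpotent at the generic point. At each zero of $\xi$ the operator $V$ is nilpotent, so $\xi$ has at most $N$ distinct zeros. Counted with multiplicity, the number of zeros is
$$p(\lambda+m)-(p\lambda-m)=(p+1)m .$$

The canonical connection on $\Phi^*\mathbb E$ has no poles. It induces a linear map
$$\theta:\mathcal I\to(\Phi^*\mathbb E/\mathcal I)\otimes\Omega_C .$$
Suppose $\theta=0$. Then $\mathcal I$ is horizontal. By (F2), $\mathcal L^\perp$ and hence $\mathcal L$ are generically horizontal. This gives $\langle\nabla\mathcal L,\mathbb E\rangle=0$, contrary to the hypothesis. So $\theta\neq0$, and it has $2m-p\lambda+2g(C)-2$ zeros with multiplicity.

Near a zero $c$ of $\xi$, pull back a frame of $\mathbb E$ to get a horizontal frame $e_1,e_2$ of $\Phi^*\mathbb E$, with $e_1$ spanning $\Phi^*\mathcal L$. Then $\mathcal I$ is spanned by $e_1+fe_2$ for some function $f$. In these frames $\xi=f$ and $\theta=df$. So $\operatorname{ord}_c\xi\le1+\operatorname{ord}_c\theta$. Summing over the zeros of $\xi$ gives
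$$(p+1)m\le N+2m-p\lambda+2g(C)-2 .\qquad\blacksquare$$

## 6. Genus six

By Lemma 2.1 and (F1), it suffices to find a point of $U^\circ$ whose resolvent has $p$-rank $0$. **Assume that there is none.** We construct a curve of resolvents of $p$-rank $1$ that violates Lemma 5.1.

### Step 1. A curve of non-ordinary resolvents

Let $Z\subset U$ be the zero locus of the Hasse invariant $\det V$ of the resolvent. Take $\eta$ and $s$ from Proposition 3.1, and let $x=(X_s,P)\in R_\eta$ be a corresponding point. The resolvent at $x$ has one node and supersingular normalization, so $x\in Z$. Since $e=2$ at $x$, this point lies on no other $R_{\eta'}$.

Because $j_\eta$ is nonconstant, $R_\eta\cap Z$ is finite. So $Z$ is a divisor, and any component of $Z$ through $x$ meets $U^\circ$. Let $B\subset\mathcal X$ be the closure of such a component. By our assumption, its generic resolvent has $p$-rank exactly $1$.

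We use the notation and the normalized degrees of §4.2 for $B$. Define $\mathcal L,m,\sigma$ as in Lemma 5.1, with $m$ and $\sigma$ normalized in the same way.

By assumption, $V$ is nonzero at every point over $U^\circ$. Proposition 4.3(a) and (d) therefore give $\sigma\le n_3+7w\le\lambda$. By Lemma 5.1(a),
$$m\ge\tfrac12(p-2)\lambda .\tag{2}$$

### Step 2. The hypothesis of Lemma 5.1(b) holds

Let $\rho:\Omega_7\to\Omega_C\otimes k(C)$ be the codifferential of $C\to\mathcal M$. It is nonzero, because $C\to B$ is separable and $\mathcal X\to\overline{\mathcal M}_{2,1}$ is unramified by Lemma 2.2.

The interior of $\mathcal M$ is smooth over $\mathcal M_2$. So the pullback of $\mathcal G$ to $C$ injects into $\Omega_7$. It is killed by $\rho$, and its degree is $\frac{3p-1}{p-1}\mu\ge3\mu$.

Since $\beta$ is generically nondegenerate, the map $\mathcal G\to\Psi$ is nonzero. Hence $\Omega_7=\mathcal G+\Omega_6$ at the generic point, and $\rho$ is nonzero on $\Omega_6$. This says that the Kodaira–Spencer map $\kappa=\rho|_{\mathrm{Sym}^2\mathbb E_H}$ of $H$ is nonzero.

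The kernel of $\mathcal G\to\Psi$ is an invertible subsheaf of $\Omega_6$, of degree at least $3\mu-\deg\Psi$. Let $\mathcal N$ be its intersection with $\mathrm{Sym}^2\mathbb E_H$. Then $\kappa(\mathcal N)=0$, and Proposition 4.3(a) and (b) give
$$\deg\mathcal N\ge3\mu-(4w+6\mu)-n_3\ge-\lambda .$$

Suppose that $\kappa$ vanishes on the rank two subbundle $\mathcal L\cdot\mathbb E_H\cong\mathcal L\otimes\mathbb E_H$. This subbundle is then the whole kernel of $\kappa$, so it contains $\mathcal N$. Thus $\mathcal N\otimes\mathcal L^{-1}$ is an invertible subsheaf of $\mathbb E_H$ of degree at least $m-\lambda$. Proposition 4.3(c) gives $m\le3\lambda$, which contradicts (2).

### Step 3. The genus of $B$

Put $L=8W+13(p-1)F$. By Proposition 4.3(a), the degree of $\mathbb E_H$ on any irreducible curve $B'$ meeting $U^\circ$ is at most $L\cdot B'$.

Take $B'$ general in a very ample linear system. It is not contained in the closure of $Z$, and it meets $B$ in $B\cdot B'$ distinct points of $U^\circ$. The Hasse invariant is a nonzero section of $(\det\mathbb E_H)^{p-1}$ over a cover of $B'$, and it vanishes above these points. Hence
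$$B\cdot B'\le(p-1)\,L\cdot B'.$$
By continuity, this inequality holds with $B'$ replaced by any nef class. If $B^2\ge0$ then $B$ is nef, so
$$B^2\le(p-1)(8w+13\mu)\le5(p-1)\lambda .$$
The same bound is trivial if $B^2<0$.

Also $K_{\mathcal X}\equiv\omega-2F$, so $K_{\mathcal X}\cdot B\le(w+6\mu)/3\le\lambda$. By adjunction, the normalization $\widetilde B$ satisfies
$$2g(\widetilde B)-2\le5p\lambda .$$

Let $S\subset\widetilde B$ be the set of points not lying over $U^\circ$. At most $w+5\mu\le2\lambda$ of them lie over $W$ or over a singular fibre. At each remaining point, the stable resolvent is defined over $\widetilde B$ itself and is singular and not of compact type. Each such point contributes at least $1$ to $\deg\delta_0(H)\le10\lambda$. Therefore
$$\#S+2g(\widetilde B)-2\le(5p+12)\lambda .\tag{3}$$

### Step 4. The contradiction

Let $C_1\to\widetilde B$ be the Galois cover obtained by adjoining the $3$-torsion of the Jacobian of the generic resolvent. It is étale outside $S$. Its group embeds in $\mathrm{Sp}_4(\mathbb F_3)$, which has order $2^7\cdot3^4\cdot5$, so the cover is tame. If $S_1$ is the preimage of $S$, then
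$$\#S_1+2g(C_1)-2=\deg(C_1/\widetilde B)\,\bigl(\#S+2g(\widetilde B)-2\bigr).$$

By Raynaud's criterion the Jacobian has semistable reduction over $C_1$, so the resolvent has a stable model there [DM]. The hypothesis of Lemma 5.1(b) is unaffected by separable base change, so it holds on $C_1$ by Step 2. By our assumption, all fibres of $p$-rank $0$ lie over $S_1$.

Apply Lemma 5.1(b) on $C_1$ and divide by $\deg(C_1/\widetilde B)$. With (2) and (3), this gives
$$(5p+12)\lambda\ \ge\ p\lambda+(p-1)m\ \ge\ \Bigl(p+\tfrac12(p-1)(p-2)\Bigr)\lambda .$$
Since $\lambda>0$, we get $p^2-11p-22\le0$. This is false for $p\ge23$, and Theorem B is proved. ∎

## 7. The primes below 23

The Hermitian curve of degree $p^r+1$ is supersingular, and so is every curve it dominates. It dominates the Fermat curve of degree $d$ whenever $p^r\equiv-1\pmod d$. The Fermat curve of degree $2d$ dominates $y^2=x^d+1$.

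**Genus 5.**

- For $p=2$ use [GV]. For $p=3,5$ use [BP, Theorems 1.2 and 1.3].
- For $p=7,13,17,19$ we have $p^5\equiv-1\pmod{22}$. Take $y^2=x^{11}+1$.
- For $p=11$ take $y^2=x^{11}+x$, a quotient of the Hermitian curve $y^{12}=x^{11}+x$.

**Genus 6.**

- For $p=2,3,7,13,17,19$, some power of $p$ is $-1$ modulo $5$. Take the Fermat quintic.
- For $p=5,11$ we have $5^2\equiv11^6\equiv-1\pmod{26}$. Take $y^2=x^{13}+1$.

Together with Theorem B, this proves Theorem A. ∎
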